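# Non-saturation of the club filter on a fixed cofinality, without reflection and without strong club guessing

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\kappa$ and $\lambda$ be infinite regular cardinals with $\kappa^+<\lambda$. We give a short direct construction of $\lambda^+$ stationary subsets of $S^\lambda_\kappa$ with pairwise bounded intersections. This proves the non-saturation theorem of Džamonja and Shelah for successors of singulars, with no use of its weak reflection hypothesis, and also its extension by Gitik and Shelah. The proof needs one chain of elementary submodels and the basic properties of clubs.

As a by-product, $2^\mu=\mu^+$ implies $\diamondsuit(S^{\mu^+}_{\operatorname{cf}(\mu)})$ for every singular $\mu$.

## §0. Introduction.

Let $\lambda=\mu^+$, where $\mu>\operatorname{cf}(\mu)=\kappa>\aleph_0$. An ordinal $\eta$ *weakly reflects* at $\kappa$ if for every $h:\eta\to\kappa$ there is a $\delta<\eta$ of cofinality $\kappa$ such that $h$ is strictly increasing on no club of $\delta$. The Main Theorem 1.13 of Džamonja and Shelah [DjSh 545] says that if some $\eta\in(\kappa,\lambda)$ weakly reflects at $\kappa$, then the club filter of $\lambda$ restricted to cofinality $\kappa$ is not $\lambda^+$-saturated. Their proof combines a stationary set in $I[\lambda]$, club guessing and canonical functions.

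Gitik and Shelah [GiSh 577] removed the reflection hypothesis. Together with earlier results of Shelah, their work gives the conclusion for all regular $\kappa,\lambda$ with $\kappa^+<\lambda$. Their proof is the simplest one known to us; see [Ko], [Kr] and [Ma] for other accounts and extensions. It argues by contradiction, in four stages.

1. Stabilizing a sequence of well-founded trees yields club guessing by points of high cofinality, on any stationary set of points of cofinality $\kappa$.
2. Saturation makes the guessing succeed almost everywhere on a smaller stationary set.
3. A second use of saturation glues such sequences along a maximal antichain.
4. A further recursion on clubs refutes the resulting strong guessing principle.

The first section gives a proof which has no trees, no gluing and no strong guessing principle, and which quotes no club guessing theorem. We intersect the clubs of an elementary submodel $M$ and show that short initial segments of the intersection can be computed from their suprema by a function in $M$. This gives a ladder system which guesses some non-stationary subset of each club, and the antichain is then immediate.

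Several ingredients are borrowed. The two steps in Lemma 1.2, dropping to a club and descending along a ladder, come from Shelah's club guessing arguments ([Sh 365], [GiSh 577, Proposition 3]). Looking at the first point of cofinality $\kappa$ in an intersection of clubs is the idea of [GiSh 577, Lemma 3]. That a $\clubsuit$-like sequence turns almost disjoint sets into an antichain is standard (see [Ma]). What we believe to be new is Lemma 1.2 and its use in Claim 1.3.a.

The second section is not needed for the Main Theorem. There the same lemma gives a weak club principle in ZFC. By a theorem of Rinot, this settles a question of Shelah about $\diamondsuit$.

**Notation 0.0** (0) $S^\lambda_\kappa=\{\delta<\lambda:\operatorname{cf}(\delta)=\kappa\}$. For a club $C$, the club of its nonzero limit points is $\operatorname{acc}(C)$.

(1) $\mathcal D_\lambda$ is the club filter of $\lambda$. For stationary $S$, the filter $\mathcal D_\lambda\restriction S$ is *$\lambda^+$-saturated* if among any $\lambda^+$ stationary subsets of $S$, some two have stationary intersection.

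## §1. The club filter on the points of a fixed cofinality.

We begin by fixing a model and the club that it determines.

**Notation 1.0** Let $\kappa<\theta<\lambda$ be infinite regular cardinals.

(0) Choose an increasing chain $\langle M_\xi:\xi<\theta\rangle$ of elementary submodels of $(H((2^\lambda)^+),\in)$, each of size $<\theta$, with
$$\xi\cup\{\kappa,\theta,\lambda\}\subseteq M_\xi\in M_{\xi+1}.$$
Let $M$ be its union. Then $M$ is an elementary submodel and $\theta\subseteq M$.

(1) Let $E_\xi$ be the intersection of the clubs of $\lambda$ which belong to $M_\xi$. These clubs decrease with $\xi$, and $E_\xi\in M_{\xi+1}$. Let $E=\bigcap_{\xi<\theta}E_\xi$. Since $\theta<\lambda$, this is a club, and it is contained in every club of $\lambda$ which belongs to $M$. Enumerate $\{0\}\cup E$ increasingly as $\langle\beta_i:i<\lambda\rangle$.

(2) Fix a sequence $\langle e_\gamma:\gamma<\lambda\rangle\in M$ such that for limit $\gamma>0$, the map $e_\gamma:\operatorname{cf}(\gamma)\to\gamma$ is increasing, continuous and cofinal. Read $e_\gamma(\xi)$ as $0$ in all other cases.

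**Observation 1.1** (1) A subset of $\lambda$ which belongs to $M$ and meets $E$ is stationary.

(2) A set of size $<\theta$ which is disjoint from $E$ is disjoint from some $E_\xi$.

(3) $\operatorname{cf}(\beta_{i+1})=\theta$ for every $i$.

**Proof.** (1) Otherwise it would be disjoint from a club in $M$.

(2) The $E_\xi$ decrease and $\theta$ is regular.

(3) As $\operatorname{acc}(E_\xi)\in M_{\xi+1}$, we have $E_{\xi+1}\subseteq\operatorname{acc}(E_\xi)$. So the ordinals $\min(E_\xi\setminus(\beta_i+1))\le\beta_{i+1}$ increase strictly with $\xi<\theta$. Their supremum lies in every $E_\xi$, hence equals $\beta_{i+1}$. $\bigstar_{1.1}$

**Lemma 1.2.** Let $j<\theta$. *Then* there is $F\in M$ with $F(\delta)\in[\delta]^{<\theta}$ for all $\delta<\lambda$, such that
$$F(\beta_i)=E\cap\beta_i\quad\text{for all } i\le j.$$

**Proof.** Fix $i\le j$ and let
$$N=\{f(\beta_i): f\in M\cap{}^\lambda\lambda\}.$$
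This set contains $\beta_i$ and is closed under every function in $M\cap{}^\lambda\lambda$. We claim that $E\cap\beta_i\subseteq N$.

[Why? Suppose that $\beta\in(E\cap\beta_i)\setminus N$ and let $\gamma=\min(N\setminus\beta)$, so $\beta<\gamma\le\beta_i$.

If $\gamma\notin E$, take $\xi$ with $\gamma\notin E_\xi$. Then $\sup(E_\xi\cap\gamma)\in[\beta,\gamma)$.

If $\gamma\in E$, then $\gamma=\beta_k$ with $0<k<\theta$. So $\gamma$ is a limit ordinal of cofinality $\le\theta$, by 1.1(3) for successor $k$ and by continuity for limit $k$. Then $e_\gamma(\xi)\in[\beta,\gamma)$ for some $\xi<\theta$.

In both cases a function in $M\cap{}^\lambda\lambda$ sends $\gamma$ into $[\beta,\gamma)$, against the minimality of $\gamma$.]

Thus for each $i\le j$ and $\beta\in E\cap\beta_i$ we can choose $f\in M\cap{}^\lambda\lambda$ with $f(\beta_i)=\beta$. Fewer than $\theta$ functions are chosen, so they all lie in one $M_\xi$. Put
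$$x(\delta)=\delta\cap\{f(\delta):f\in M_\xi\cap{}^\lambda\lambda\}.$$
Then $x\in M$, each $x(\delta)$ has size $<\theta$, and $x(\beta_i)\supseteq E\cap\beta_i$ for $i\le j$. By 1.1(2), some $E_\eta$ is disjoint from $\bigcup_{i\le j}x(\beta_i)\setminus E$. Let $F(\delta)=x(\delta)\cap E_\eta$. $\bigstar_{1.2}$

**Main Theorem 1.3.** Assume that $\kappa$ and $\lambda$ are infinite regular cardinals and $\kappa^+<\lambda$.

*Then* there are $\lambda^+$ stationary subsets of $S^\lambda_\kappa$ whose pairwise intersections are bounded in $\lambda$. Hence $\mathcal D_\lambda\restriction S^\lambda_\kappa$ is not $\lambda^+$-saturated.

In particular, this holds whenever $\lambda=\mu^+$ and $\kappa=\operatorname{cf}(\mu)<\mu$.

**Proof.** For $L:\lambda\to\mathcal P(\lambda)$ and $X\subseteq\lambda$, let
$$G_L[X]=\{\delta\in S^\lambda_\kappa: L(\delta)\subseteq X\cap\delta\ \text{ and }\ \sup L(\delta)=\delta\}.$$

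**Claim 1.3.a.** There is an $L$ such that every club of $\lambda$ has a non-stationary subset $X$ with $G_L[X]$ stationary.

**Proof of 1.3.a.** Use Notation 1.0 with $\theta=\kappa^+$, and let $\alpha=\beta_\kappa\in E\cap S^\lambda_\kappa$. Lemma 1.2 gives $F\in M$ with $F(\alpha)=E\cap\alpha$. For $\xi<\theta$ define
$$L_\xi(\delta)=\{e_\gamma(\xi):\gamma\in F(\delta)\text{ and }\operatorname{cf}(\gamma)=\theta\}.$$
Then $\langle L_\xi:\xi<\theta\rangle\in M$, and by 1.1(3),
$$L_\xi(\alpha)=\{e_{\beta_{i+1}}(\xi):i<\kappa\}.$$

Suppose that no $L_\xi$ is as required. Intersecting $\theta$ counterexamples, we get a club $D$ such that

$(\ast)$ $\quad G_{L_\xi}[X]$ is non-stationary for all $\xi<\theta$ and all non-stationary $X\subseteq D$.

By elementarity we may take $D\in M$. Each $\beta_{i+1}$ then lies in $\operatorname{acc}(D)$ and has cofinality $\theta$, so
$$\{\xi<\theta:\ \beta_i<e_{\beta_{i+1}}(\xi)\in D\}$$
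is a club of $\theta$. Choose $\xi$ which belongs to these clubs for all $i<\kappa$.

Now $L_\xi(\alpha)$ consists of one point of $D$ from each interval $(\beta_i,\beta_{i+1})$ with $i<\kappa$. It is therefore cofinal in $\alpha$ and disjoint from $E$. By 1.1(2), it is contained in $X=D\setminus E_\eta$ for some $\eta<\theta$. The set $X$ is non-stationary, and
$$\alpha\in G_{L_\xi}[X]\in M.$$
By 1.1(1), $G_{L_\xi}[X]$ is stationary, contradicting $(\ast)$. $\bigstar_{1.3.a}$

*Continuation of the proof of 1.3.* Fix $L$ as in the Claim. By recursion on $\zeta<\lambda^+$ we choose non-stationary sets $X_\zeta$ with $G_L[X_\zeta]$ stationary. At stage $\zeta$ there are at most $\lambda$ earlier sets, so a diagonal intersection gives a club which meets each of them in a bounded set. Choose $X_\zeta$ inside this club, by the Claim.

If $\epsilon<\zeta$, then $X_\epsilon\cap X_\zeta\subseteq\gamma$ for some $\gamma<\lambda$, and so $G_L[X_\epsilon]\cap G_L[X_\zeta]\subseteq\gamma+1$. The sets $G_L[X_\zeta]$ for $\zeta<\lambda^+$ are as required. $\bigstar_{1.3}$

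## §2. The $\clubsuit^-_S$ principle.

Let $\mu$ be singular, $\kappa=\operatorname{cf}(\mu)\ge\aleph_0$ and $\lambda=\mu^+$. Shelah [Sh 922] proved that $2^\mu=\lambda$ implies $\diamondsuit(S)$ for every stationary $S\subseteq\lambda\setminus S^\lambda_\kappa$. Whether it implies $\diamondsuit(S^\lambda_\kappa)$ is asked in [GiSh 577, Problem 7] and [Ri 2, Question 1]. The answers known to us need additional hypotheses, such as weak square or reflection (see [Ri 2, §1]). We show that Lemma 1.2 makes these unnecessary.

The following principle is Rinot's version of one from [DjSh 545, §2].

**Definition 2.0.** For stationary $S\subseteq\lambda$, the principle $\clubsuit^-_S$ says that there is a sequence $\langle\mathcal P_\delta:\delta\in S\rangle$ such that:

(i) $\mathcal P_\delta\subseteq[\delta]^{<\mu}$ and $|\mathcal P_\delta|\le\mu$.

(ii) For every unbounded $X\subseteq\lambda$, the set $\{\delta\in S:(\exists B\in\mathcal P_\delta)\ \sup(B\cap X)=\delta\}$ is stationary.

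**Fact 2.1** (Rinot [Ri 1], building on [Sh 922]; see also [Ri 2, §1]). If $S\subseteq S^\lambda_\kappa$ is stationary, $\clubsuit^-_S$ holds and $2^\mu=\lambda$, *then* $\diamondsuit(S)$ holds.

**Theorem 2.2.** $\clubsuit^-_S$ holds for $S=S^\lambda_\kappa$. Consequently, $2^\mu=\lambda$ implies $\diamondsuit(S^\lambda_\kappa)$.

**Proof.** Use Notation 1.0 with $\theta=\kappa^{++}<\mu$, and take $F$ from Lemma 1.2 with $j=\kappa^+$. As in [DjSh 545, 2.7], write every $\gamma<\lambda$ as $\bigcup_{\epsilon<\kappa}a^\gamma_\epsilon$ with $|a^\gamma_\epsilon|\le\mu_\epsilon$, where $\langle\mu_\epsilon:\epsilon<\kappa\rangle$ is a cofinal sequence of cardinals below $\mu$. We may take this system of sets in $M$. For $\delta\in S$ let
$$\mathcal P_\delta=\Bigl\{\bigcup_{\gamma\in F(\delta)}a^\gamma_\epsilon:\ \epsilon<\kappa\Bigr\}.$$
This sequence belongs to $M$ and satisfies (i). By elementarity, it suffices to check (ii) for unbounded $X\in M$.

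Every $\beta_{i+1}$ is a limit point of such an $X$. So for $i<\kappa^+$ there is $\epsilon(i)<\kappa$ such that $a^{\beta_{i+1}}_{\epsilon(i)}$ meets $X\setminus\beta_i$. Choose $I\subseteq\kappa^+$ of order type $\kappa$ on which $\epsilon(i)$ has a constant value $\epsilon$, and let $\alpha=\beta_{\sup I}\in E\cap S$.

For $i\in I$ we have $\beta_{i+1}\in F(\alpha)$, so $\bigcup_{\gamma\in F(\alpha)}a^\gamma_\epsilon$ meets $X$ cofinally in $\alpha$. Thus the set in (ii) belongs to $M$ and contains $\alpha$. It is stationary by 1.1(1). The second assertion follows by Fact 2.1. $\bigstar_{2.2}$

**Concluding Remarks 2.3.** (0) The proof of 1.3 needs a regular $\theta$ strictly between $\kappa$ and $\lambda$. It says nothing about $\mathcal D_{\kappa^+}\restriction S^{\kappa^+}_\kappa$.

(1) In both theorems, working with the whole of $S^\lambda_\kappa$ ensures that the point $\alpha$ supplied by $E$ is in our set. An arbitrary stationary $S\subseteq S^\lambda_\kappa$ would not do. At the successor of a singular cardinal of cofinality $\kappa$, the filter $\mathcal D_\lambda\restriction S$ can consistently be $\lambda^+$-saturated for some such $S$, by work of Foreman and of Jech and Woodin (see [GiSh 577, §0]).
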